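# On the Threshold Energy of Random MAX-k-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many clauses of a random $k$-SAT formula can be satisfied by a stable algorithm, meaning one whose output changes little when a single clause is resampled. Local and message-passing algorithms are examples. At clause density $c\,2^k\log k/k$ and for large $k$, we determine the answer to leading order for every $c>0$. i) One sweep of greedy local search leaves at most a fraction $\big((1-c^{-1/2})_+^2+o_k(1)\big)2^{-k}$ of the clauses violated. ii) No stable algorithm does better, although the formula is satisfiable. This gives the algorithmic counterpart, for stable algorithms, of the MAX-$k$-SAT threshold of Achlioptas, Naor and Peres. The threshold is the energy at which the local entropy around a reference assignment changes sign at short distances.

## I. INTRODUCTION

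### A. Background and Motivation

We consider a formula $\Phi$ of $m$ independent uniformly random clauses of length $k$ on $n$ variables. Let $H_\Phi(x)$ be the number of clauses violated by $x\in\{-1,+1\}^n$. A random assignment violates $N=2^{-k}m$ clauses on average, and we say that $x$ *$p$-satisfies* $\Phi$ if $H_\Phi(x)\le(1-p)N$. Achlioptas, Naor and Peres [2] showed that such assignments exist up to the density
$$
\frac mn=(1+o_k(1))\,\frac{2^k\log2}{p+(1-p)\log(1-p)} .\tag{1}
$$
We ask up to which density they can be found.

For $p=1$, the Fix algorithm of Coja-Oghlan [6] succeeds up to $(1-o_k(1))2^k\log k/k$, which is where the solution space shatters [1]. Running Fix on a fraction $p$ of the clauses gives a $p$-satisfying assignment up to $1/p$ times this density. For small $p$, the algorithm of Coppersmith et al. [7] reaches densities of order $2^k/(kp^2)$. The negative results rest on the overlap gap property of Gamarnik and Sudan [8], and concern the two ends of the range of $p$:

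- Bresler and Huang [5] ruled out local and low-degree algorithms above $4.911\cdot 2^k\log k/k$ when $p\ge1-k^{-2}$. Huang and Sellke [10] strengthened the low-degree result to vanishing success probability.
- When the density tends to infinity first, Jones et al. [11] transferred the branching overlap gap barrier for spin glasses [9] to suitable random constraint satisfaction problems.

To our knowledge, the algorithmic threshold was not known for any fixed $p\in(0,1)$ and any general class of algorithms.

Our starting point comes from the symmetric binary perceptron. Following the local entropy approach of Baldassi et al. [3], Barbier, El Alaoui, Krzakala and Zdeborová [4] plant an atypically good solution and count the solutions around it by a first moment. They work at the vanishing distance where the entropy of the flipped set balances the cost of the constraints, and obtain explicit thresholds. They leave open whether such thresholds govern algorithms. We carry their computation over to MAX-$k$-SAT and prove that here the resulting threshold is the algorithmic one.

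### B. Summary of our results

*a. The threshold energy.* Write $\ell=\log k$ and $m/n=c\,2^k\ell/k$. We show that the smallest value of $H_\Phi/N$ reached by stable algorithms tends, as $k\to\infty$, to
$$
u_*(c)=\big(1-c^{-1/2}\big)_+^2 .\tag{2}
$$
Equivalently, for fixed $p\in(0,1)$, stable algorithms find $p$-satisfying assignments up to the density
$$
\frac mn=(1+o_k(1))\,\frac{2^k\log k}{k\,\big(1-\sqrt{1-p}\big)^2}\tag{3}
$$
and not beyond. This is below (1) by a factor of order $k/\log k$. It exceeds the density obtained from Fix for every $p<1$, by a factor close to $4/p$ when $p$ is small.

*b. Local entropy around a low-energy assignment.* Formula (2) has a short heuristic derivation. Plant an assignment with $uN$ violated clauses, $u<1$, and flip $an/k$ variables, with $a$ small. There are about $e^{a\ell n/k}$ ways to do so. The numbers of repaired and of broken clauses are roughly Poisson with means $auN$ and $aN$. The first exceeds the second with probability about $e^{-aN(1-\sqrt u)^2}$. The annealed local entropy of assignments with no larger energy is therefore
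$$
\frac{a\ell}{k}\Big[1-c\,(1-\sqrt u)^2\Big],\tag{4}
$$
which is negative exactly when $u<u_*(c)$.

*c. From the planted picture to algorithms.* Equation (4) concerns typical assignments of a given energy, while an algorithm may return very atypical ones. We therefore apply the first moment to a long sequence of assignments, called a ladder, so that the entropy of the reference point is shared among many steps. Sequences chosen greedily along an interpolation were used by Wein [12] and in [5]. Two further ingredients give the sharp constant for every $p$.

- We push the output of the algorithm down to an approximate local minimum. A step of the ladder then cannot be undone at a profit, and this event carries the cost in (4). That stable algorithms have trouble with local minima is also the theme of [10].
- We cut the ladder into blocks, and each block ignores the clauses used by earlier ones. The costs of the blocks then add up.

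### C. Organization of the paper and the level of rigour

Section II states the main theorem. Section III defines ladders and reduces the lower bound to two statements about them, which are proved in Sections IV and V. Section VI analyses the greedy sweep, and Section VII concludes. The derivation of (4) is only motivation. Sections II to VI are rigorous and use nothing beyond standard probabilistic inequalities.

## II. DEFINITIONS AND MAIN THEOREM

Let $\Sigma=\{-1,+1\}^n$. A clause is a pair $(I,s)\in[n]^k\times\{-1,+1\}^k$. It is violated by $x$ if the *pattern* $x_I=(x_{I_1},\dots,x_{I_k})$ equals $s$. Its $j$th literal is true if $x_{I_j}\ne s_j$. The clauses of a random formula are independent and uniform.

We write $x^{\oplus i}$ for $x$ with coordinate $i$ flipped, and $d_H$ for the Hamming distance. Distances and sizes of sets are measured in units of $n/k$:
$$
\rho(x,y)=\frac kn\,d_H(x,y),\qquad \|J\|=\frac kn\,|J| .
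$$
We let $n\to\infty$ with $k$ fixed, and "w.h.p." means with probability $1-o(1)$. The notation $o_k(1)$ refers to the subsequent limit $k\to\infty$.

Let $x(\omega)\in\Sigma$ be a function of independent coordinates $\omega=(\omega_e)$, and let $\omega^{(e)}$ be $\omega$ with coordinate $e$ resampled. Define
$$
\mathcal D(x)=\sum_e\mathbb E\,d_H\big(x(\omega),x(\omega^{(e)})\big)^2 .
$$
For a real function $f$, define $\mathcal D(f)$ in the same way with $|f(\omega)-f(\omega^{(e)})|$ in place of the distance.

An algorithm is a map $A(\Phi,\xi)\in\Sigma$, where $\xi$ is an independent seed. It is **stable** if $\mathcal D(A)\le n^{2-\gamma}$ for some $\gamma>0$ and all large $n$, the sum being over the $m$ clauses with the seed unchanged. Thus resampling one clause may change almost $\sqrt n$ output bits in root mean square. The running time is unrestricted.

The degree of a variable is the number of positions in the formula that hold it. All degrees are at most $\log n$, except with probability $n^{-\omega(1)}$. Hence every local algorithm of radius $o(\log n/\log\log n)$ on the factor graph is stable. This includes message passing with that many rounds.

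The **greedy sweep** starts from $x=(1,\dots,1)$. For $i=1,\dots,\lfloor n/2\rfloor$, it flips $x_i$ if this strictly decreases $H_\Phi$.

**Theorem 1.** *Fix $c,\delta>0$. For all $k\ge k_0(c,\delta)$ and $m=\lfloor c\,2^k\ell n/k\rfloor$:*

*(a) The greedy sweep is stable, and w.h.p. its output $x$ satisfies $H_\Phi(x)\le(u_*(c)+\delta)N$.*

*(b) For every stable algorithm $A$, w.h.p. $H_\Phi(A(\Phi,\xi))\ge(u_*(c)-\delta)N$.*

Part (b) is proved in Sections III to V, and part (a) in Section VI.

## III. LADDERS AND THE REDUCTION TO A SINGLE FORMULA

Fix $c>1$ and $0<u<u_*(c)$, so that $c(1-\sqrt u)^2>1$. In the definitions below, and in Sections IV and V, the number of clauses satisfies
$$
c\,\ell n/k\le N\le 2c\,\ell n/k .\tag{5}
$$
Let $\varepsilon\in(0,1/2)$ be a small constant depending on $(c,u)$, and set
$$
r=\ell^2,\qquad B=\lceil\ell^3\rceil,\qquad M=2\log B .
$$

A *block* is a sequence $y_0,\dots,y_B\in\Sigma$. Let $U_b$ be the set of variables on which $y_0,\dots,y_b$ do not all agree. For $b\ge1$, put
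$$
J_b=U_b\setminus U_{b-1},\qquad d_b=\min_{b'<b}\rho(y_b,y_{b'}).
$$
A **ladder** consists of a centre $y^*\in\Sigma$ and $k$ blocks $(y^q_b)_{0\le b\le B}$, $q\in[k]$, with the following properties.

- **(L1)** $\rho(y_0^q,y^*)\le2r$ for every $q$.
- **(L2)** Points in different blocks are at distance $\rho\ge r/3$.
- **(L3)** In each block and for each $b\ge1$, we have $\|J_b\|\le\varepsilon+\varepsilon^2$ and $d_b\le M+1$. Moreover, either $\|J_b\|\ge\varepsilon$ (a *fresh* step), or $\|J_b\|<\varepsilon$ and $d_b\ge M$ (a *long* step).

A clause $(I,s)$ is *available* to block $q$ if $I$ has distinct entries and $d_H(s,y_I)\ge2$ for every point $y$ of the blocks $1,\dots,q-1$. Let $H_q(y)\le H_\Phi(y)$ count the violated clauses of $\Phi$ that are available to block $q$, and let
$$
R_q(y)=\sum_{i=1}^n\big(H_q(y)-H_q(y^{\oplus i})\big)_+ .
$$
This quantity vanishes at the local minima of $H_q$. We say that $\Phi$ **carries** the ladder if
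$$
H_q(y_b^q)\le uN\quad\text{and}\quad R_q(y_b^q)\le\varepsilon^2N\qquad\text{for all }q,b.\tag{6}
$$

**Theorem 2.** *If $\varepsilon$ is small enough and $k$ is large enough, then w.h.p. a random formula carries no ladder.*

Call a formula *tame* if its degrees are at most $\log n$ and their squares sum to at most $C_kn$. By Markov's inequality we may choose $C_k$, depending only on $k$ and $c$, so that a random formula is tame with probability at least $1/2$.

**Proposition 3.** *Fix $u'<u$ and let $k$ be large. For every $\gamma>0$ the following holds for large $n$. Let $\Phi$ be a fixed tame formula, and let $x(\omega)\in\Sigma$ be a function of independent coordinates such that*
$$
\mathcal D(x)\le n^{2-\gamma},\qquad \mathbb E H_\Phi(x)\le u'N,\qquad \big|\mathbb E\rho\big(x(\omega),x(\omega')\big)-r\big|\le\tfrac12,
$$
*where $\omega'$ is an independent copy of $\omega$. Then $\Phi$ carries a ladder.*

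We now deduce the lower bound. We repeatedly use the Efron–Stein inequality $\operatorname{Var}f\le\mathcal D(f)/2$.

*Proof of Theorem 1(b).* We may assume $u=u_*(c)-\delta>0$. Suppose that $H_\Phi(A)\le uN$ with probability at least $\pi_0>0$ for infinitely many $n$, and restrict to these $n$. The exponent $\gamma\in(0,1)$ may decrease from line to line.

*Fixing the seed.* The seeds with conditional success probability at least $\pi_0/2$ have probability at least $\pi_0/2$. By Markov's inequality, one of them has $\mathcal D(A)\le4n^{2-\gamma}/\pi_0$. We fix this seed.

When the degrees are at most $\log n$, resampling a clause changes $H_\Phi(A(\Phi))$ by at most $1+\log n$ times the number of changed bits. So $H_\Phi(A(\Phi))$ has variance $o(n^2)$, and its mean is at most $uN+o(n)$.

*Randomizing the signs.* Let $g\in\Sigma$ be uniform, and let $g\Phi$ be obtained by replacing each clause $(I,s)$ by $(I,g_Is)$. Products of vectors are coordinatewise. Put
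$$
x=g\,A(g\Phi),
$$
a function of the $m+n$ independent coordinates $\omega=(\Phi,g)$. The formula $g\Phi$ is uniform and independent of $g$. Hence $x$ is uniform on $\Sigma$, and $H_\Phi(x)=H_{g\Phi}(A(g\Phi))$ has the same law as $H_\Phi(A(\Phi))$.

We claim that $\mathcal D(x)\le n^{2-\gamma}$. The clause coordinates contribute $\mathcal D(A)$. To handle $g_i$, flip the signs of variable $i$ in the clauses of $g\Phi$ one clause at a time. Let $D_{a,i}$ be the number of output bits of $A$ that change when clause $a$ is treated. It vanishes unless clause $a$ contains $i$.

The formulas before and after this operation are both uniform. Compare each with the formula in which clause $a$ is resampled. This gives
$$
\mathbb E D_{a,i}^2\le4\,\mathbb E\Big[\mathbf 1\{\text{clause }a\text{ contains }i\}\;d_H\big(A(\Phi),A(\Phi^{(a)})\big)^2\Big].
$$
Flipping $g_i$ changes at most $1+\sum_aD_{a,i}$ bits of $x$. By Cauchy–Schwarz and the degree bound, the coordinates $g_i$ contribute at most $2n+8k(\log n)\mathcal D(A)+o(1)$. This proves the claim.

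*Choosing the scale.* For a set $S$ of coordinates, let $\omega^{(S)}$ be $\omega$ with $S$ resampled, and put $\sigma(S)=\mathbb E\rho(x(\omega),x(\omega^{(S)}))$. By the triangle inequality, $\sigma$ is subadditive on disjoint sets. It is $o(1)$ on singletons, and it equals $k/2$ on the set of all coordinates.

Split the coordinates into $K=\lceil\sqrt k\rceil$ groups, each containing at most $\lceil m/K\rceil$ clauses. Some group has $\sigma\ge k/(2K)\ge r$. Adding its coordinates one at a time, we find a subset $S$ with $\sigma(S)=r+o(1)$. Let $\Phi_0$ consist of the $m_0$ clauses outside this group. It is a uniformly random formula, and $N_0=2^{-k}m_0=(1-o_k(1))N$.

*Conclusion.* Condition on all coordinates outside $S$. This fixes $\Phi_0$ and leaves $x$ as a function of the coordinates in $S$. The variance of $\rho(x(\omega),x(\omega^{(S)}))$ is $o(1)$, and that of $H_\Phi(x)$ is $o(n^2)$. So w.h.p. their conditional means are $r+o(1)$ and at most $uN+o(n)$, respectively. By Markov's inequality, w.h.p. the conditional value of $\mathcal D(x)$ is at most $n^{2-\gamma}$.

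Choose $c_1\in(c/2,c)$ and $u<u'<u_1<u_*(c_1)$. For large $k$, the formula $\Phi_0$ satisfies (5) with $c_1$, and $uN+o(n)\le u'N_0$. Also $H_{\Phi_0}\le H_\Phi$. Proposition 3, with parameters $(c_1,u_1)$, shows that $\Phi_0$ carries a ladder with probability at least $1/2-o(1)$. This contradicts Theorem 2. ∎

## IV. CONSTRUCTING A LADDER

We need two lemmas. The first gives concentration along a whole interpolation. It is a version of the forward–backward martingale decomposition of Lyons and Zheng [13].

**Lemma 4.** *Let $\omega,\omega'$ be independent copies. Let $\omega^t$ take its first $t$ coordinates from $\omega'$ and the others from $\omega$. For every real $f$ and $\theta>0$,*
$$
\mathbb P\Big(\max_t|f(\omega^t)-\mathbb Ef|\ge4\theta\Big)\le2\mathcal D(f)/\theta^2 .
$$

*Proof.* Let $\bar f_t$ be the average of $f(\omega^t)$ over coordinate $t$. Put $a_t=f(\omega^t)-\bar f_t$ and $b_t=f(\omega^{t-1})-\bar f_t$, so that
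$$
f(\omega^t)-f(\omega)=\sum_{e\le t}a_e-\sum_{e\le t}b_e .
$$
The $a_t$ are martingale differences for the filtration generated by $(\omega,\omega'_{\le t})$. Read in decreasing order of $t$, the $b_t$ are martingale differences for the filtration generated by $(\omega',\omega_{\ge t})$. Both sequences have total variance $\mathcal D(f)/2$.

By the inequalities of Kolmogorov and Chebyshev, outside an event of probability $3\mathcal D(f)/(2\theta^2)$, the following are all smaller than $\theta$ in absolute value: the initial sums of the $a_t$, the terminal sums of the $b_t$, and $f(\omega)-\mathbb Ef$. An initial sum of the $b_t$ is a difference of two terminal sums, and the claim follows. ∎

The second lemma moves $x$ to an approximate local minimum without destroying its stability. Lipschitz constants refer to $d_H$.

**Lemma 5.** *In the setting of Proposition 3, fix blocks $1,\dots,q-1$. There is an $O(\log n)$-Lipschitz map $T:\Sigma\to\Sigma$ such that, for all $z\in\Sigma$,*
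$$
H_q(Tz)\le H_q(z),\qquad d_H(z,Tz)\le H_q(z),
$$
*and such that $\mathbb E R_q(Tx(\omega))\le\varepsilon^2N/2$.*

*Proof.* Since $\Phi$ is tame, there is a constant $\Delta$ such that the variables of degree above $\Delta$ have total degree at most $\varepsilon^2N/4$. They contribute at most this much to $R_q$. Call the other variables *light*, and let $R'$ be their contribution.

Colour the light variables with $\chi=k\Delta$ colours so that no two of the same colour share a clause. In a *round*, pick a colour and flip every variable of that colour whose flip alone would decrease $H_q$. These variables share no clause. So $H_q$ drops by exactly their contribution to $R'$, and by at least one for each flip.

Start from $x(\omega)$ and run $t_0=\lceil4\chi/\varepsilon^2\rceil$ rounds with independent uniform colours. The expected drop in a round is $1/\chi$ times the expectation of $R'$ before that round. The total expected drop is at most $N$. So before some round we have $\mathbb ER'\le\chi N/t_0\le\varepsilon^2N/4$. Fix a sequence of colours for the preceding rounds for which this bound holds, and let $T$ perform these rounds.

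A change in one input bit spreads only along paths of at most $t_0$ light variables, starting from one of its at most $k\log n$ neighbours. Hence $T$ is $O(\log n)$-Lipschitz. ∎

*Proof of Proposition 3.* Let $y^*_i$ be a most likely value of $x_i(\omega)$. Since $\min(t,1-t)\le2t(1-t)$, we have $\mathbb E\rho(x,y^*)\le r+\frac12$. By the triangle inequality, every fixed $y$ has $\mathbb E\rho(x,y)\ge\frac r2-\frac14$.

Suppose that blocks $1,\dots,q-1$ have been built, and let $T$ be given by Lemma 5. Draw $B+1$ independent copies of $\omega$, called *checkpoints*. Join consecutive checkpoints by changing one coordinate at a time. This gives a path of assignments $x$, and a path of images $Tx$.

The functions $H_\Phi$ and $R_q\circ T$, and the Hamming distance to a fixed point, are $O(\log^2n)$-Lipschitz. Composed with $x(\omega)$, each therefore has $\mathcal D=o(n^2)$. We apply Lemma 4 to a bounded number of such functions and segments. W.h.p., at every point of the path,
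$$
H_\Phi(x)\le uN,\qquad R_q(Tx)\le\varepsilon^2N,\qquad\rho(x,y^*)\le r+1,\qquad\rho(x,y)\ge\tfrac r2-1,
$$
the last for all points $y$ of the earlier blocks. It follows from Lemma 5 and (5) that $\rho(x,Tx)\le kN/n\le2c\ell$. Since $r=\ell^2$, for large $k$ every image $Tx$ satisfies (6) and the distance requirements in (L1) and (L2).

Two more properties hold w.h.p.

- By Markov's inequality, no step of the path changes more than $n^{1-\gamma/4}$ bits of $x$. Consecutive images are therefore within distance $\rho\le\varepsilon^2$.
- By Efron–Stein, the values of $x$ at any two checkpoints are at distance $\rho\ge r-1$. Their images are therefore more than $2M$ apart.

Fix a path with all these properties, and let $y_0$ be its first image. Given $y_0,\dots,y_{b-1}$, let $y_b$ be the first later image $y$ such that
$$
\big\|\{i\notin U_{b-1}:y_i\ne(y_0)_i\}\big\|\ge\varepsilon\qquad\text{or}\qquad\min_{b'<b}\rho(y,y_{b'})\ge M .
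$$
The image just before $y_b$ satisfies neither condition, and one step changes both quantities by at most $\varepsilon^2$. This gives (L3).

If the selection runs to the end of the path, every image is within distance $M$ of a selected point. No selected point is within distance $M$ of the images of two checkpoints. So at least $B+1$ points are selected, and the first $B+1$ form block $q$. ∎

## V. MOMENT ESTIMATES

We prove Theorem 2 by comparing the number of ladders with the probability of carrying a given one. In this section $C$ denotes constants that depend only on $u$. We take $\varepsilon$ small, then $k$ large, then $n$ large.

**Lemma 6.** *There are at most $\exp\big(kBN(\varepsilon+2\varepsilon^2)/c\big)$ ladders.*

*Proof.* A set of size at most $n'$ has at most $(en'/t)^t$ subsets of size at most $t\le n'$. There are $2^n$ choices of $y^*$, and then at most $e^{2r\ell n/k}$ choices of each $y_0^q$.

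Given $y_0,\dots,y_{b-1}$, there are at most $\exp\big(((\varepsilon+\varepsilon^2)\ell+1)n/k\big)$ choices of $J_b$. This set determines $y_b$ outside $U_{b-1}$. On $U_{b-1}$, the point $y_b$ differs from one of at most $B$ earlier points in at most $(M+1)n/k$ places. Since $\|U_{b-1}\|\le B$, this leaves at most $B\exp\big((M+1)\log(eB)\,n/k\big)$ choices.

The logarithm of the number of ladders is therefore at most
$$
kB\,\frac{\ell n}{k}\Big[\varepsilon+\varepsilon^2+\frac{1+(M+1)\log(eB)}{\ell}+\frac{2r}{B}+\frac{\log2}{B\ell}+o(1)\Big].
$$
The three fractions in the bracket are $o_k(1)$, and $\ell n/k\le N/c$. ∎

Now fix a ladder. Put $v=\sqrt u$, and define $\lambda,\mu>0$ by
$$
e^{-\lambda}=v,\qquad1-e^{-\mu}=(e^\lambda-1)(\varepsilon+2\varepsilon^2).
$$
Then $\mu\le(1/v-1)\varepsilon+C\varepsilon^2$. For a given block, write $z_b=(y_b)_I$. To step $b\ge1$ we attach a function of the clause $(I,s)$:
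$$
w_b=\begin{cases}\displaystyle\lambda\sum_{j:\,I_j\in J_b}\big(\mathbf 1\{s=z_b^{\oplus j}\}-\mathbf 1\{s=z_b\}\big)-\mu\,\mathbf 1\{s=z_b\}&\text{for a fresh step,}\\[2mm]-\lambda\,\mathbf 1\{s=z_b\}&\text{for a long step.}\end{cases}
$$
Let $W_q$ equal $\sum_bw_b$ on the clauses available to block $q$, and zero on the others. Let $W=\sum_qW_q$. Let $n_F$ and $n_L$ be the numbers of fresh and long steps, so that $n_F+n_L=kB$.

**Lemma 7.** *For $I$ uniform in $[n]^k$,*
$$
\mathbb E_I\sum_s\big(e^{W(I,s)}-1\big)\le-n_F\big((1-v)\varepsilon-C\varepsilon^2\big)-n_L\big(1-v-\varepsilon^2\big).
$$

We postpone the proof to the end of the section.

*Proof of Theorem 2.* Suppose that $\Phi$ carries the ladder. Sum $w_b$ over the clauses of $\Phi$ available to block $q$. For a fresh step, (6) shows that the sum is
$$
\lambda\sum_{i\in J_b}\big(H_q(y_b^{\oplus i})-H_q(y_b)\big)-\mu H_q(y_b)\ge-(\lambda\varepsilon^2+\mu u)N\ge-\big(v(1-v)\varepsilon+C\varepsilon^2\big)N .
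$$
For a long step it is at least $-\lambda uN\ge-v(1-v)N$, because $\lambda\le1/v-1$. Adding these bounds gives a lower bound on the sum of $W$ over the clauses of $\Phi$.

The $m$ clauses are independent, and for a random clause
$$
\mathbb Ee^{W}=1+2^{-k}\,\mathbb E_I\sum_s(e^W-1).
$$
By Markov's inequality and Lemma 7, the probability that $\Phi$ carries the ladder is at most
$$
\exp\Big(-N\Big[n_F\big((1-v)^2\varepsilon-C\varepsilon^2\big)+n_L\big((1-v)^2-\varepsilon^2\big)\Big]\Big)\le\exp\Big(-kBN\big((1-v)^2\varepsilon-C\varepsilon^2\big)\Big).
$$
By Lemma 6, the expected number of ladders carried by $\Phi$ is at most
$$
\exp\Big(kBN\varepsilon\Big[\frac1c-(1-\sqrt u)^2+C\varepsilon\Big]\Big).
$$
Up to the term $C\varepsilon$, the bracket is the one in (4) divided by $c$. It is negative for small $\varepsilon$. ∎

*Proof of Lemma 7.* If $\rho(y,y')\ge t$, then $d_H(y_I,y'_I)$ dominates a $\mathrm{Bin}(k,t/k)$ variable. Hence
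$$
\mathbb P_I\big(d_H(y_I,y_I')\le1\big)\le(1+t)e^{1-t}.\tag{7}
$$

*One block.* We first ignore availability. Put $S_b=w_1+\dots+w_b$ and $S_0=0$. Then $\sum_s(e^{S_B}-1)$ is the sum over $b$ of the increments
$$
\Gamma_b=\sum_se^{S_{b-1}(I,s)}\big(e^{w_b(I,s)}-1\big).
$$
Multiplying all assignments by $y_0$, and $s$ by $z_0$, we may assume that $y_0=(1,\dots,1)$.

For a long step, $\Gamma_b\le-(1-v)\mathbf 1\{S_{b-1}(I,z_b)=0\}$. The indicator equals one unless $z_b$ is within Hamming distance one of an earlier pattern of the block. By (7), this has probability at most $B(1+M)e^{1-M}=o_k(1)$. Thus
$$
\mathbb E\Gamma_b\le-(1-v)+o_k(1).\tag{8}
$$

For a fresh step, call position $j$ *outer* if $I_j\notin U_{b-1}$. Let $\mathcal G$ record which positions are outer, and the value of $I_j$ at the other positions. Let $h$ be the pattern that equals $+1$ at the outer positions and agrees with $z_b$ elsewhere. Both $h$ and the function $S_{b-1}(I,\cdot)$ are $\mathcal G$-measurable. Moreover, $S_{b-1}(I,s)=0$ whenever $s$ has a $-1$ at an outer position.

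Let $X$ be the number of positions with $I_j\in J_b$. These are exactly the outer positions at which $z_b$ equals $-1$. We treat the term $s=h$ of $\Gamma_b$ separately.

The value $w_b(I,h)$ is $-\mu$ if $X=0$, is $\lambda$ if $X=1$, and is zero otherwise. Given $\mathcal G$, the variable $X$ is $\mathrm{Bin}(k',\pi)$, where $k'\le k$ and
$$
\pi=\frac{|J_b|}{n-|U_{b-1}|}\le\frac{\varepsilon+\varepsilon^2}{k-B}.
$$
For large $k$ this gives $\mathbb P(X=1\mid\mathcal G)\le(\varepsilon+2\varepsilon^2)\,\mathbb P(X=0\mid\mathcal G)$. By the choice of $\mu$,
$$
\mathbb E\big[e^{w_b(I,h)}-1\mid\mathcal G\big]\le0 .
$$
So the term $s=h$ has nonpositive expectation, whatever the value of $S_{b-1}(I,h)$.

Every other $s$ with $w_b(I,s)\neq0$ has a $-1$ at an outer position, so $S_{b-1}(I,s)=0$. If $X=0$ there is no such $s$. If $X=1$, the only one is $z_b$, which contributes at most $-(1-v)$. If $X\ge2$, the pattern $z_b$ contributes a negative amount, and $X$ other patterns contribute $e^\lambda-1$ each.

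Unconditionally, $X$ is $\mathrm{Bin}(k,a/k)$ with $a=\|J_b\|\in[\varepsilon,\varepsilon+\varepsilon^2]$. So $\mathbb P(X=1)\ge a(1-a)$ and $\mathbb E[X;X\ge2]\le a^2$. Therefore
$$
\mathbb E\Gamma_b\le-(1-v)\varepsilon+C\varepsilon^2 .\tag{9}
$$

*Availability.* Passing from $S_B$ to $W_q$ deletes the terms $e^{S_B}-1$ with $(I,s)$ unavailable. Each term is at least $-1$, and it can be negative only if $s\in\{z_1,\dots,z_B\}$. By (L2) and (7), the clause $(I,z_b)$ is unavailable with probability at most
$$
k(B+1)(1+r/3)\,e^{1-r/3}+k^2/n=o_k(1)+o(1).
$$
So the deletion adds at most this amount per step to the bounds (8) and (9).

*Different blocks.* If $W_q(I,s)\ne0$, then $s$ is within Hamming distance one of a pattern of block $q$. The clause $(I,s)$ is then unavailable to all later blocks. The functions $W_q$ thus have disjoint supports, and $e^W-1=\sum_q(e^{W_q}-1)$. Summing (8) and (9) over all steps proves the lemma. ∎

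## VI. ANALYSING THE GREEDY SWEEP

We now prove Theorem 1(a), with $m$ as in that theorem. Let $\mathcal F_i$ be generated by all the signs $s$ and by the entries $I_j$ that are smaller than $i$. The other positions are *hidden*. Given $\mathcal F_i$, they hold independent uniform variables from $\{i,\dots,n\}$. All these variables still equal $+1$ just before step $i$. So the current assignment and the truth value of every literal are $\mathcal F_i$-measurable.

### A. The energy reached

It suffices to reach energy $uN$ for a fixed $u\in(u_*(c),1)$. Then $c(1-\sqrt u)^2<1$. Choose $\eta\in(0,1/2)$ so small that
$$
a_1=(1-\eta)^2u,\qquad a_2=\frac{1+\eta}{1-\eta}\qquad\text{satisfy}\qquad c\big(\sqrt{a_2}-\sqrt{a_1}\big)^2<1 .
$$
Choose $\theta\in(0,\eta)$ with $(e\theta/\eta)^\eta\le1/4$. For large $k$, the following hold w.h.p.

1. The initial energy is at most $2N$.
2. Under every $x\in\Sigma$, at most $(1+\eta)kN$ clauses have exactly one true literal. Indeed, for fixed $x$ this number is binomial with mean $kN\sim c\ell n$, and Chernoff's bound gives a failure probability below $e^{-n}$.
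3. At most $\eta uN$ clauses have more than $\eta k$ positions holding variables in $[1,\theta n]$. Indeed, each clause has this property with probability at most $(e\theta/\eta)^{\eta k}\le4^{-k}$.

Call a step $i\le\theta n$ *active* if, just before it, the violated clauses have at least $a_1kN$ hidden positions in total, and at most $(1+\eta)kN$ clauses have exactly one true literal. This event is $\mathcal F_i$-measurable. Under 2 and 3, every step $i\le\theta n$ that starts at energy at least $uN$ is active.

Condition on $\mathcal F_i$ at an active step. Let $X$ count the violated clauses that contain $i$. Let $Y$ count the clauses whose only true literal is on variable $i$. These concern disjoint sets of clauses, so $X$ and $Y$ are independent. Each is a sum of independent Bernoulli variables with parameters $O(1/n)$, and
$$
\mathbb EX\ge a_1c\ell-o(1),\qquad\mathbb EY\le a_2c\ell .
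$$
With probability $1-O(1/n)$, no clause has two true literals on variable $i$. In that case the flip changes the energy by at most $Y-X$.

Let $P_1,P_2$ be independent Poisson variables with means $a_1c\ell$ and $a_2c\ell$. By Poisson approximation, the sweep flips $x_i$ with probability at least $\mathbb P(P_1>P_2)-o(1)$. Taking $j=\lfloor c\ell\sqrt{a_1a_2}\rfloor$ and using Stirling's formula,
$$
\mathbb P(P_1>P_2)\ge\mathbb P(P_1=j+1)\,\mathbb P(P_2=j)\ge k^{-c(\sqrt{a_2}-\sqrt{a_1})^2-o_k(1)} .
$$
So there is $\beta>0$, independent of $k$, such that each active step is a flip with conditional probability at least $k^{-1+\beta}$.

By Azuma's inequality, w.h.p. either some step $i\le\theta n$ is not active, or there are at least $\theta k^{-1+\beta}n/2$ flips. For large $k$ this number exceeds $2N\le2c\ell n/k$. Each flip lowers the energy by at least one, so the second alternative contradicts 1. Hence w.h.p. some step starts at energy below $uN$, and the energy never increases afterwards.

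### B. Stability

Consider the $m+1$ independent clauses formed by $\Phi$ and a resampled version of one of its clauses. Mark the two versions of that clause. For $i=1,\dots,\lfloor n/2\rfloor$, mark variable $i$ if it lies in a marked clause, and in that case mark all clauses containing it. By induction on $i$, the sweeps on the two formulas differ only at marked variables.

Let $Z_i$ be the number of marked variables and clauses before step $i$, so that $Z_1=2$. Given $\mathcal F_i$, variable $i$ is marked with probability at most $2kZ_i/n$. If it is, $Z_i$ increases by one plus the number of unmarked clauses containing $i$. That number is independent of the marking of $i$, and it is dominated by $\mathrm{Bin}(km,2/n)$. Hence
$$
\mathbb E[Z_{i+1}^2\mid\mathcal F_i]\le\big(1+O(1/n)\big)Z_i^2 .
$$
The final count therefore has bounded second moment, and the sweep has $\mathcal D=O(n)$. This completes the proof of Theorem 1. ∎

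## VII. CONCLUSION AND DISCUSSION

We have determined, to leading order in $k$, the energy that stable algorithms reach in random MAX-$k$-SAT at every density proportional to $2^k\log k/k$. It is the energy at which the planted local entropy (4) changes sign, and a single greedy sweep attains it. At this order, no stable use of longer local search or message passing brings any gain.

The result has two limits. First, our notion of stability is a mean-square condition. It does not cover every low-degree polynomial, since the output of such a polynomial may make rare macroscopic jumps. Theorem 2 makes no reference to algorithms, so an extension would only need another construction of ladders.

Second, $c$ is fixed as $k\to\infty$. We expect the gain $1-u_*(c)=2c^{-1/2}-c^{-1}$ to remain correct, up to a factor $1+o_k(1)$, when $c$ grows with $k$. This would connect (3) to the spin glass regime of [9, 11], but we have not proved it.
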